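\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bj}{\mathbf j}
\newcommand{\se}{\mathsf e}
\newcommand{\sz}{\mathsf z}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ls}{\lesssim}
\newcommand{\lap}{\lessapprox}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\pfstep}[1]{\par\smallskip\noindent\emph{#1.}}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
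\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Almost optimal well-posedness for Yang-Mills]{Almost optimal local well-posedness of the Yang-Mills equations on $\R^{1+3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Yang-Mills equations on $\R^{1+3}$ are locally well-posed for large data of regularity $H^s\times H^{s-1}$ for all $\frac12<s\le1$. This reaches the scaling exponent $\frac12$, except for the endpoint; the result was known for $s>\frac34$. The solutions are constructed in a gauge which is Coulomb at high frequencies and temporal at low frequencies. We also show that the temporal gauge itself does not suffice: for non-abelian groups it exhibits norm inflation when $\frac12<s<\frac23$.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Cauchy problem for the Yang-Mills equations on Minkowski space $\R^{1+3}$ with large, rough data. Klainerman and Machedon \cite{KM} solved it in $H^1\times L^2$, and Oh \cite{Oh1} gave a second proof based on the Yang-Mills heat flow. Scaling suggests that a local theory should exist in $H^s\times H^{s-1}$ for every $s>\frac12$. For the Maxwell-Klein-Gordon system this was proved by Machedon and Sterbenz \cite{MS}. For Yang-Mills the known range has been $s>\frac34$ since the work of Tao \cite{Tao}. Here we treat all $s>\frac12$.

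\subsection{The Yang-Mills equations on $\R^{1+3}$}
The metric has signature $(-+++)$. Greek indices run over $0,\dots,3$ and latin indices over $1,2,3$. Let $\mathfrak G$ be a compact group of unitary matrices, and fix an invariant inner product on its Lie algebra $\mathfrak g$. For a $\mathfrak g$-valued 1-form $A_\alpha$, put $D_\alpha=\partial_\alpha+[A_\alpha,\cdot]$ and $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta]$. The equations are
\begin{equation}\label{YM}\tag{YM}
D^\alpha F_{\alpha\beta}=0 .
\end{equation}
They are invariant under the gauge transforms $U\cdot A=UAU^{-1}-\partial U\,U^{-1}$ and under the scaling $A\mapsto\ell A(\ell t,\ell x)$, which preserves $\dot H^{1/2}$. The electric field is $E_k=F_{0k}$. The initial data $(a,e)=(A_k,E_k)|_{t=0}$ must satisfy the constraint
\begin{equation}\label{gauss}
\dv e+[a^k,e_k]=0 .
\end{equation}

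\subsection{Statement of the Main Theorem}
Let $\cH^s=\{a\in L^3(\R^3):\nabla a\in H^{s-1}\}$. This space contains $H^s$ for $s\ge\frac12$, and $\cH^1=\dot H^1\cap L^3$ is the space used in \cite{Oh1}.

\begin{definition}
An \emph{admissible $H^s$ initial data set} is a pair $(a,e)\in\cH^s\times H^{s-1}$ satisfying \eqref{gauss}. Data are \emph{regular} if they lie in $H^\infty=\bigcap_kH^k$, and a solution is \emph{regular} if it lies in $C^\infty_tH^\infty_x$. A distributional solution is \emph{admissible} if $(A_\alpha,F_{\alpha\beta})$ is a limit of regular solutions in $C_t(\cH^s\times H^{s-1})$.
\end{definition}

\begin{MainTheorem}
Let $\frac12<s'<s\le1$ and $R>0$. There are $T,N,C>0$ and a map $(a,e)\mapsto A$, defined on all admissible $H^s$ data with $\nrm{(a,e)}_{\cH^s\times H^{s-1}}<R$, with the following properties.
\begin{enumerate}
\item $A$ is an admissible solution on $[-T,T]$ with data $(a,e)$, and
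\[\nrm{(A,F)}_{C_t(\cH^s\times H^{s-1})}\le C\nrm{(a,e)}_{\cH^s\times H^{s-1}}.\]
Every admissible solution on $[-T,T]$ with these data equals $U\cdot A$ for some $\mathfrak G$-valued $U$ with $U(0)=I$ and $\partial_{t,x}U\in L^\infty_tL^3_x$.
\item The map is continuous from $\cH^s\times H^{s-1}$ to $C_t(\cH^s\times H^{s-1})$. Any two of these solutions satisfy
\[\nrm{(A-A',F-F')}_{C_t(\cH^{s'}\times H^{s'-1})}\le C\nrm{(a-a',e-e')}_{\cH^{s'}\times H^{s'-1}}.\]
\item Regular data give regular solutions.
\item There is a time-independent $U_0\in I+H^{s+1}$ such that $\tilde A=U_0\cdot A$ obeys the following gauge condition: $\partial^k\tilde A_k$ has spatial frequencies in $\{|\xi|\le N\}$, and $\tilde A_0$ has spatial frequencies in $\{|\xi|\ge N\}$.
\end{enumerate}
\end{MainTheorem}

The theorems of \cite{KM,Oh1,Tao} are stated in the temporal gauge $A_0=0$. Our second result shows that this gauge has to be given up.

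\begin{theorem}\label{thm:temp}
Let $\mathfrak g$ be non-abelian, $\frac12<s<\frac23$ and $t_0>0$. There are regular data tending to $0$ in $H^s\times H^{s-1}$ whose solutions $A^\dagger$ in the temporal gauge satisfy $\sup_{0\le t\le t_0}\nrm{A^\dagger(t)}_{H^s}\to\infty$.
\end{theorem}

We now compare with earlier work. Tao's theorem \cite{Tao} covers small data with $s>\frac34$. Oh and Tataru \cite{OT} removed the smallness assumption; see also Gavrus \cite{Ga}, who proved global well-posedness for $s>\frac56$. Gavrus records the extension of Tao's theorem to $s>\frac12$ as an open question. By our two theorems, that extension is false in the temporal gauge and true after a change of gauge.

In the Lorenz gauge, the work of Selberg and Tesfahun \cite{ST}, Tesfahun \cite{Te} and Pecher \cite{Pe1} has led to the range $s>\frac57$, under the extra hypothesis that the curvature lies in $H^r$ with $r>-\frac17$ (see the account in \cite{Ho}). There are also results at or near scaling in other spaces: Fourier-Lebesgue spaces \cite{Pe2}, and Besov spaces with angular regularity \cite{Ho}.

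Three questions are not settled here: the endpoint $s=\frac12$, Lipschitz dependence in $\cH^s$ itself, and the temporal gauge for $\frac23\le s\le\frac34$.

\subsection{Overview of the arguments}
\pfstep{1. The obstruction}
A high frequency wave packet moving in a direction $\om\in S^2$ carries a charge, and the field of this charge travels with it. This field does not disperse. Its Fourier transform lies near the null hyperplane $\tau=\om\cdot\xi$ rather than near the light cone. Machedon and Sterbenz \cite{MS} discovered that its effect on other waves is tamed by a cancellation between the elliptic and hyperbolic parts of the potential. For \eqref{YM} such fields also interact with each other, so the cancellation has to persist to all orders.

\pfstep{2. The function space}
We put these fields into the solution space as atoms, and add them to a space of $X^{s,1/2}$ type. An atom is transported in a direction $\om$, and it is bounded pointwise by the density of waves moving in nearly that direction. The $X^{s,1/2}$ component carries a second norm, defined by testing against atoms. With these choices the inverse of the Maxwell operator maps the dual space back into the space.

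Sums over null directions go back to Tataru's null frame spaces \cite{Ta}. Our second norm plays the role of the auxiliary $L^1_t$-based norms of Klainerman and Tataru \cite{KT} and of Krieger and Tataru \cite{KrT}.

\pfstep{3. The null structure}
In terms of the potential and the self-dual curvature, the equations are quadratic and of first order. To each unknown and each $\om$ we attach a subspace of allowed polarizations. The only structure we use is that the nonlinearity respects these subspaces. This contains the cancellation of \cite{MS}, and is close in spirit to the treatment of the Maxwell-Dirac system in \cite{DFS}. All nonlinear estimates then follow from a single trilinear estimate.

\pfstep{4. Logarithms}
The trilinear estimate is scale invariant up to logarithms of the highest frequency. We absorb these by measuring space-time norms at a slightly lower regularity. The loss is recovered from an energy estimate, as in the scheme of \cite{IKT}.

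\subsection{Outline of the paper}
Sections \ref{sec:not} and \ref{sec:pre} contain notation and basic estimates. In Section \ref{sec:red} the Main Theorem is reduced to an a priori estimate. In Section \ref{sec:norms} that estimate is reduced to a linear and a trilinear estimate, which are proved in Sections \ref{sec:lin} and \ref{sec:tri}. Theorem \ref{thm:temp} is proved in Section \ref{sec:temp}.

\section{Notations and Conventions}\label{sec:not}
We write $L^pL^q$ for $L^p_tL^q_x$. Frequencies are dyadic numbers $\ge1$. The Littlewood-Paley projection $P_1$ is supported in $|\xi|\le2$, and $P_\la$ in $\la/2\le|\xi|\le2\la$ for $\la\ge2$. The sharp projection to $|\xi|>1$ is $P_>$.

We write $B\lap B'$ if $B\le C(\log2\Lambda)^CB'$, where $\Lambda$ is the largest frequency involved. Thus sums over dyadic parameters between $1$ and $C\Lambda$ cost nothing.

Plane waves are $e^{i(x\cdot\xi-t\tau)}$, and $\Xi=(\tau,\xi)$. Given $\om\in S^2$, let $\xi_\perp$ be the component of $\xi$ orthogonal to $\om$, and put
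\begin{gather*}
\ell_\om=\tau-\om\cdot\xi,\qquad |\Xi|_\om=(|\xi_\perp|^2+\ell_\om^2)^{1/2},\\
q=|\xi|^2-\tau^2=|\xi_\perp|^2-\ell_\om(2\om\cdot\xi+\ell_\om).
\end{gather*}
The multiplier $Q_\sigma$ localizes smoothly to $\jp{\ell_\om}\sim\sigma$. \emph{Slabs of length $m$} are the pieces of a smooth partition of unity subordinate to the sets $|\om\cdot\xi-jm|\le m$, $j\in\mathbb Z$.

For $|\xi|\sim\la$ we define the truncated modulation and the velocity by
\[d=1+\min\big(\big||\tau|-|\xi|\big|,\la\big),\qquad v=\operatorname{sgn}(\tau)\,\xi/|\xi| .\]
If also $|\tau|\ls\la$, then $\la d\sim\la+|q|$ and
\begin{gather}
|\ell_\om|=\tfrac12|\xi||v-\om|^2+O(d),\qquad \la|v-\om|\ls|\Xi|_\om\ls\la|v-\om|+d,\label{geo1}\\
|\ell_\om-\ell_{\om'}|\ls|\om-\om'||\xi_\perp|+\la|\om-\om'|^2 .\label{geo2}
\end{gather}
Suppose that $\Xi_1+\Xi_2+\Xi_3=0$, $|\tau_i|\ls|\xi_i|\sim\la_i$ and $\la_1\ls\la_2\sim\la_3$. Expanding $q(\Xi_1+\Xi_2)$ gives the usual resonance inequality
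\begin{equation}\label{geo3}
\la_1|v(\Xi_1)-v(\Xi_2)|^2\ls\max_id(\Xi_i).
\end{equation}

\section{Preliminaries}\label{sec:pre}
Fix $K\sim\jp x^{-4}$ on $\R^3$ with $\hat K$ compactly supported, and let $K_r=r^3K(r\,\cdot)$. If the spatial frequency of $f$ lies in a cube of side $O(r)$, then $|f|\ls K_r*|f|$. For any $f$, almost orthogonality gives
\begin{equation}\label{orth}
K_r*|f|^2\ls\sum_cK_r*|f_c|^2 ,
\end{equation}
where the $f_c$ are the Fourier restrictions of $f$ to the cubes of a grid of side $r$.

\subsection{Weights}
A \emph{free wave of type $(\om,\eta)$} is either a travelling profile $\phi_0(x-t\om)$, or a half wave $e^{\mp it|\nabla|}\phi_0$ with $|\pm\xi/|\xi|-\om|\le\eta$ on the support of $\hat\phi_0$. We always require $\nrm{\phi_0}_{L^2}\le1$.

\begin{definition}
Let $\om\in S^2$ and $m\ge1$. A function $w\ge0$ on $\R^{1+3}$ is a \emph{basic weight} if for some $\eta\in[0,2]$:
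\begin{itemize}
\item[(W1)] $w$ is bounded by an average of functions $|\phi|^2$, where the $\phi$ are free waves of type $(\om,\eta)$;
\item[(W2)] $\eta\nrm{K_r*w}_{L^1L^\infty}\le rm$ for all $1\le r\le m$.
\end{itemize}
The class $\cW(\om,m)$ consists of the nonnegative functions bounded by a countable convex combination of basic weights.
\end{definition}

This class is convex, lies in the unit ball of $L^\infty L^1$, and is stable under convolution with probability measures on $\R^{1+3}$. Replacing $m$ by a comparable number changes it only by a constant factor. We write $|g|\ls B\,\cW(\om,m)$ if $|g|\ls Bw$ for some $w\in\cW(\om,m)$, and likewise with $\lap$.

\begin{lemma}\label{lem:wt}
Let $w\in\cW(\om,m)$ and $1\le r,\nu\ls m$.
\begin{enumerate}
\item If $|g|\in\cW(\om',r)$ and $g$ has spatial frequency in a cube of side $O(r)$, then $|\om-\om'|\int w|g|\ls mr$.
\item If $\nrm f_{L^\infty L^2}\le1$ and $f$ has spatial frequency in a cube of side $O(\nu)$, then $|f|w\ls m\nu^{1/2}\,\cW(\om,r)$.
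\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $w$ is basic, with parameter $\eta$.

(1) Put $\vartheta=|\om-\om'|$. It suffices to bound $\vartheta\int w\,K_r*w'$ for a basic weight $w'\in\cW(\om',r)$ with parameter $\eta'$. If $\vartheta\le2(\eta+\eta')$, use (W2) for the weight with the larger parameter and the $L^\infty L^1$ bound for the other.

Otherwise, by (W1) and \eqref{orth}, it suffices to show $\nrm{\phi\phi'}_{L^2}^2\ls r^2/\vartheta$ for free waves of types $(\om,\eta)$ and $(\om',\eta')$, when $\phi'$ has frequency in a cube of side $r$. Let $h,h'$ be their dispersion relations. For fixed $\xi$, the function $\zeta\mapsto h(\zeta)+h'(\xi-\zeta)$ has derivative at least $\vartheta/2$ in the direction of $\om-\om'$, on a convex set of diameter $O(r)$ containing all relevant $\zeta$. The bound follows from Plancherel and Cauchy-Schwarz.

(2) Property (W1) holds because $|f|\ls\nu^{3/2}$. Let $1\le r'\le r$. At each fixed time, Cauchy-Schwarz and $|f|^2\ls K_\nu*|f|^2$ give
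\[K_{r'}*(|f|w)\ls\nrm{K_{r'}*w}_{L^\infty_x}^{1/2}\big(r'^3\nrm{K_\nu*w}_{L^\infty_x}\big)^{1/2}.\]
Hence $\eta\nrm{K_{r'}*(|f|w)}_{L^1L^\infty}\ls m\nu^{1/2}r'^2$.
\end{proof}

\subsection{Waves}
A \emph{wave at frequency $\la$} is a function $f$ with Fourier support in $\{|\xi|\sim\la,\ |\tau|\ls\la\}$, equipped with one of two norms. A \emph{conic} wave has modulation $d$ and norm $\nrm{d^{1/2}\hat f}_{L^2}$. A \emph{flat} wave with direction $\om'$ has modulation $\jp{\ell_{\om'}}$ and norm $\nrm{\jp{\ell_{\om'}}^{1/2}\hat f}_{L^2}$. Both norms are square summable under Fourier restriction to boundedly overlapping sets.

\begin{lemma}\label{lem:wave}
Let $f$ be a wave of norm $\le1$ at frequency $\la$, with spatial frequency in a cube of side $O(r)$, where $1\le r\ls\la$.
\begin{enumerate}
\item $\nrm f_{L^\infty L^2}\lap1$ and $\nrm f_{L^\infty}\lap r^{3/2}$. If the modulation is $\gtrsim\sigma$, then $\nrm f_{L^2}\ls\sigma^{-1/2}$ and $\nrm f_{L^2L^\infty}\ls r^{3/2}\sigma^{-1/2}$.
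\item If $f$ is conic, then $\nrm f_{L^2L^\infty}\lap(r\la)^{1/2}$.
\item If $f$ is flat with direction $\om$, or conic with $|v-\om|\ls r/\la$ on its Fourier support, then $|f|^2\lap\cW(\om,r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Foliating the Fourier support by translates of the cone or of the hyperplane, we write $f$ as a superposition of free waves multiplied by factors $e^{it\sigma}$, with total mass $\lap1$. This and Bernstein's inequality give (1). By Cauchy-Schwarz we also get (W1) in (3), with $\eta=0$ in the flat case and $\eta\ls r/\la$ in the conic case.

Part (2) is the localized Strichartz estimate of \cite{KT}, at the endpoint with a logarithmic loss. The half wave kernel localized to the cube is $O(r^3(1+|t|r^2/\la)^{-1})$. So the $TT^*$ kernel for modulations $\sim\sigma$ has $L^1L^\infty$ norm $\lap\sigma r\la$, which proves (2). Finally, (2) and \eqref{orth} give $\nrm{K_{r'}*|f|^2}_{L^1L^\infty}\lap r'\la$ for conic $f$ and $r'\le r$. This is (W2).
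\end{proof}

If $f$ and $f'$ satisfy the hypothesis of (3) with directions $\om$ and $\om'$, Lemma \ref{lem:wt}(1) gives
\begin{equation}\label{bil}
\nrm{ff'}_{L^2}\lap r|\om-\om'|^{-1/2}.
\end{equation}

\section{Reduction of the Main Theorem to Theorem \ref{thm:apr}}\label{sec:red}
We work in the gauge
\begin{equation}\label{G}\tag{G}
P_>\partial^kA_k=0,\qquad A_0=P_>A_0 .
\end{equation}
Let $B=(F_{23},F_{31},F_{12})$ and $\Psi=E+iB$. The equations \eqref{YM} and the Bianchi identity read
\begin{equation}\label{max}
\partial_t\Psi-i\curl\Psi=\bj:=-[A_0,\Psi]+i[A\times\Psi],\qquad\dv\Psi=\varrho:=-[A\cdot\Psi].
\end{equation}
Here $\times$ and $\cdot$ involve the spatial components and are taken with the Lie bracket. We write $J(A,\Psi)=(\varrho,\bj)$. The definition of $F$ and \eqref{G} give
\begin{gather}
P_>A_\alpha=P_>\Delta^{-1}\partial^k\big(F_{k\alpha}-[A_k,A_\alpha]\big),\label{ell}\\
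\partial_tA_k=E_k+\partial_kA_0+[A_k,A_0].\label{low}
\end{gather}

For a regular solution on $[0,T]$ define
\begin{align*}
\se_\la&=\la^{1/2}\nrm{P_\la A}_{L^\infty L^2}+\la^{-1/2}\nrm{P_\la\Psi}_{L^\infty L^2}\qquad(\la\ge2),\\
\se_1&=\textstyle\sum_k\nrm{P_1A_k}_{L^\infty L^4}+\nrm{P_1A_0}_{L^\infty L^2}+\nrm{P_1\Psi}_{L^\infty L^2}.
\end{align*}
Let $\se^0_\la$ be the same quantities at $t=0$. For the difference of two solutions we write $\delta\se_\la$ and $\delta\se_\la^0$. Put $\epsilon=s-\frac12$ and $\epsilon'=s'-\frac12$.

\begin{theorem}[A priori estimates]\label{thm:apr}
There is $\varepsilon_0=\varepsilon_0(s,s')>0$ such that the following holds for regular solutions on $[0,T]$, $T\le1$, which satisfy \eqref{G} and $\nrm{\la^\epsilon\se^0_\la}_{\ell^2}\le\varepsilon_0$.
\begin{enumerate}
\item If $\gamma_\la>0$ and $2^\epsilon\gamma_\la\le\gamma_{2\la}\le8\gamma_\la$, then $\nrm{\gamma_\la\se_\la}_{\ell^2}\ls\nrm{\gamma_\la\se^0_\la}_{\ell^2}$.
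\item For two such solutions, $\nrm{\la^{\epsilon'}\delta\se_\la}_{\ell^2}\ls\nrm{\la^{\epsilon'}\delta\se^0_\la}_{\ell^2}$.
\end{enumerate}
\end{theorem}

By \eqref{low}, these bounds also control $P_1(A_k(t)-A_k(0))$ in $L^2_x$, and likewise for differences.

\subsection{Preliminary results}
We use the Sobolev product rules $\cH^s\cdot\cH^s\subset H^{2s-3/2}$ and $\cH^s\cdot H^{s-1}\subset H^{2s-5/2}$. We also use the theorem of Eardley and Moncrief \cite{EM} (see also \cite{Oh1,Oh2}): regular data have a unique global regular solution in the temporal gauge.

\begin{lemma}\label{lem:dens}
Regular data are dense among admissible $H^s$ data.
\end{lemma}
\begin{proof}
Choose $a_n\to a$ in $\cH^s$ and $e_n\to e$ in $H^{s-1}$, with $a_n,e_n\in H^\infty$. Let $D_n$ be the covariant gradient of $a_n$. Then $D_n\cdot e_n\to0$ in $H^{s-2}$.

The operators $D_n\cdot D_n-\Delta$ are uniformly bounded from $H^s$ to $H^{s-2+\epsilon}$. So for a fixed large $L$, a contraction argument gives $\varphi_n\to0$ in $H^s$, supported at frequencies $>L$, such that $e_n'=e_n+D_n\varphi_n$ has $g_n=D_n\cdot e_n'$ supported at frequencies $\le L$. By elliptic regularity $\varphi_n\in H^\infty$. We have
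\[g_n=\dv(e_n'-e)+[a_n\cdot e_n']-[a\cdot e].\]
The low frequency part of a product in $\cH^s\cdot H^{s-1}$ lies in $L^{6/5}$, so $g_n\to0$ in $\dot H^{-1}$.

We finish as in \cite{KM,Oh1}. Kato's inequality gives $\nrm{\nabla\varphi}_{L^2}\ls(1+\nrm{a_n}_{L^3})\nrm{D_n\varphi}_{L^2}$. Hence $D_n\cdot D_n\varphi_n'=-g_n$ has a solution in $\dot H^1$, with $D_n\varphi_n'\to0$ in $L^2$ and $D_n\varphi_n'\in H^\infty$. The data $(a_n,e_n'+D_n\varphi_n')$ are regular, satisfy \eqref{gauss}, and converge to $(a,e)$.
\end{proof}

Put $\nrm a_*=\nrm{P_1a}_{L^4}+\nrm{(1-P_1)a}_{H^s}$.

\begin{lemma}\label{lem:reg}
Let $(a,e)$ be regular data with $P_>\dv a=0$ and with $\nrm a_*+\nrm{\Psi(0)}_{H^{s-1}}$ sufficiently small. Then there is a regular solution on $[0,1]$ with these data which satisfies \eqref{G} and the hypothesis of Theorem \ref{thm:apr}.
\end{lemma}
\begin{proof}
Let $(A_k,E_k)$ satisfy \eqref{gauss}, with $\nrm A_*$ small. By contraction, the equation
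\begin{equation}\label{A0}
A_0=-P_>\Delta^{-1}\dv\big(E+[A,A_0]\big)
\end{equation}
has a unique solution, and $\nrm{A_0}_{H^s}\ls\nrm E_{H^{s-1}}$. It depends smoothly on $(A_k,E_k)$, in the norms with index $s$ and with index $s'$. Substituting $\dv E=-[A\cdot E]$, we see that it is also a smooth map from $H^2\times H^1$ to $H^3$, bounded on bounded sets.

Let $A^\dagger$ be the temporal solution. Consider $\partial_tU=-A_0U$, $U(0)=I$, where $A_0$ is given by \eqref{A0} with $A_k=(U\cdot A^\dagger)_k$ and $E=UE^\dagger U^{-1}$. This is an ODE in the group of $\mathfrak G$-valued maps in $I+H^3$. The translates of $A^\dagger$ depend smoothly on the translation parameter, so those of $U$ do too. Hence $A=U\cdot A^\dagger$ is regular. It satisfies \eqref{G} by \eqref{low} and \eqref{A0}.

Theorem \ref{thm:apr} with $\gamma_\la=\la^\epsilon$ keeps $\nrm{A(t)}_*$ small. With $\gamma_\la=\la^{3/2}$ it bounds $(A,E)$ in $H^2\times H^1$. So $A_0$ and $U-I$ stay bounded in $H^3$, and the solution continues to $t=1$.
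\end{proof}

\subsection{Proof of the Main Theorem}
By time reversal it suffices to consider $t\ge0$.

\pfstep{Step 1: Scaling and the initial gauge}
The space $\cH^s$ embeds in some $L^p$ with $3<p\le4$. So rescaling by a factor depending only on $R,s,s'$ makes $\nrm a_*+\nrm{\Psi(0)}_{H^{s-1}}$ as small as we wish. Following \cite{Tao}, we then look for $U_0=e^\chi$ with $P_>\dv(U_0\cdot a)=0$ by solving
\[\chi=P_>\Delta^{-1}\dv\big(e^\chi ae^{-\chi}-(\nabla e^\chi\,e^{-\chi}-\nabla\chi)\big).\]
The right side is a contraction on small balls of $H^{s+1}$ and of $H^{s'+1}$. The solution depends smoothly on $a$, and is Lipschitz from $\cH^{s'}$ to $H^{s'+1}$. By translation invariance, $\chi\in H^\infty$ if $a\in H^\infty$. The transformed data are still small.

\pfstep{Step 2: Regular data}
For regular data we apply Lemma \ref{lem:reg}, transform by $U_0^{-1}$, and undo the scaling. Theorem \ref{thm:apr} gives the estimates in (1) and (2) for these solutions. Parts (3) and (4) hold by construction.

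\pfstep{Step 3: Rough data}
Take regular data converging in $\cH^s\times H^{s-1}$. The corresponding sequences $(\la^\epsilon\se^0_\la)$ form a precompact subset of $\ell^2$. So $\nrm{\gamma_\la\se^0_\la}_{\ell^2}$ is uniformly bounded for some $\gamma$ as in Theorem \ref{thm:apr}(1) with $\gamma_\la/\la^\epsilon\to\infty$. The high frequency tails of the solutions are therefore uniformly small in $C_t(\cH^s\times H^{s-1})$. The solutions are Cauchy at the level $s'$, so they converge at the level $s$.

By Lemma \ref{lem:dens}, the solution map extends continuously to all admissible data in the ball. The equations, the estimates and the gauge condition pass to the limit.

\pfstep{Step 4: Uniqueness}
Let $\hat A$ be a limit of regular solutions $\hat A^n$ whose data converge to $(a,e)$. Let $A^n$ be our solutions with the same data as $\hat A^n$. Both can be put in the temporal gauge, so $\hat A^n=U_n\cdot A^n$ with $U_n(0)=I$. Then $\partial_\alpha U_n=U_nA^n_\alpha-\hat A^n_\alpha U_n$ is bounded in $L^\infty L^3$. A subsequence of $U_n$ converges in $C_tL^2_{\rm loc}$, and its limit is the required $U$. \qed

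\section{Definition of norms and reduction of Theorem \ref{thm:apr}}\label{sec:norms}
\subsection{Definition of norms}
Fix $\la\ge2$. All functions in this subsection have spatial frequency in $\la/8\le|\xi|\le8\la$. For dyadic $m$ with $\la^{1/2}\le m\le16\la$, let
\[\Omega(\om,m)=\{\la/8\le|\xi|\le8\la,\ \ m/2\le|\xi_\perp|\le2m,\ \ |\ell_\om|\le c_0m^2/\la\}.\]
The absolute constant $c_0$ is so small that $q\sim m^2$ on the larger set $\tilde\Omega$ where $\la/32\le|\xi|\le32\la$, $m/8\le|\xi_\perp|\le8m$ and $|\ell_\om|\le100c_0m^2/\la$.

\begin{definition}
An \emph{atom} with direction $\om$ and mass $m$ is a scalar function $\fa=\sum_jc_j\fa_j$, with $\sum|c_j|^2\le1$, whose \emph{pieces} $\fa_j$ have Fourier support in $\Omega(\om,m)\cap\{|\om\cdot\xi-jm|\le m\}$ and satisfy
\[\nrm{\jp{\ell_\om}^{1/2}\hat\fa_j}_{L^2}\le1,\qquad m^{3/2}|\fa_j|\in\cW(\om,m).\]
\end{definition}

Atoms are flat waves of norm $O(1)$, and an atom has $O(\la/m)$ pieces.

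A \emph{polarization} is a finite dimensional Hermitian space $V$ with a smooth family of subspaces $V_\om$, $\om\in S^2$. We write $\Pi_\om$ for the orthogonal projection to $V_\om$, and $\Pi_\om^\perp=1-\Pi_\om$. The subspaces $V_\om^\perp$ form a polarization $V^\perp$. For $V$-valued $u$ define
\begin{gather*}
u^*=d^{1/2}|\hat u|+\la^{1/2}|\Pi_v^\perp\hat u|,\qquad\nrm u_X=\nrm{u^*}_{L^2},\\
\nrm u_Y=\sup\ m\Big|\int\bar\fa\,\Pi_\om^\perp u\,dx\,dt\Big| .
\end{gather*}
The supremum is over all $\om$, $m$ and all atoms with these parameters.

Let $\mathcal A$ be the closed absolutely convex hull in $L^2$ of the functions $z\fa$, where $\fa$ is an atom with direction $\om$, $z\in V_\om$ and $|z|\le1$. The solution and source norms are
\begin{align*}
\nrm u_{S_\la(V)}&=\inf\{\nrm{u_0}_X+\nrm{u_0}_Y+C:\ u-u_0\in C\mathcal A\},\\
\nrm n_{N_\la(V)}&=\sup\{|\jp{n,\varphi}|:\ \nrm\varphi_{S_\la(V^\perp)}\le1\}.
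\end{align*}

We list some elementary properties. We have $\nrm u_{L^2}\ls\nrm u_S\ls\la\nrm u_{L^2}$, and hence $\nrm n_N\ls\nrm n_{L^2}$. By Lemma \ref{lem:wave}, the part of $u$ with $|\tau|\ls\la$ has $L^\infty L^2$ norm $\lap\nrm u_S$. By \eqref{geo1},
\begin{equation}\label{pol}
|\Pi_\om^\perp\hat u|\ls|v-\om||\hat u|+|\Pi_v^\perp\hat u|\ls\Big(\frac{|\ell_\om|+d}{\la d}\Big)^{1/2}u^* .
\end{equation}

Let $\zeta$ be a smooth function of $q/\la$ which vanishes for $|q|\le\la$ and equals $1$ for $|q|\ge2\la$. Only atoms with $m^2\ls\la$ meet the support of $1-\zeta$. So \eqref{pol} and duality give
\begin{equation}\label{near}
\begin{gathered}
\nrm{(1-\zeta)u}_S\ls\nrm{(1-\zeta)u}_X\ls\la^{1/2}\nrm{(1-\zeta)u}_{L^2},\\
\nrm{(1-\zeta)n}_{L^2}\ls\la^{1/2}\nrm n_N .
\end{gathered}
\end{equation}

Call a symbol $b$ \emph{tame} for $(\om,m)$ if $|\partial_\ell^k\partial_\xi^\beta b|\ls(m^2/\la)^{-k}m^{-|\beta|}$ on $\tilde\Omega$, in the coordinates $(\ell_\om,\xi)$. After localization to a slab, such a symbol has an integrable kernel. It therefore maps atoms with these parameters to bounded multiples of atoms.

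It follows that a bounded scalar multiplier acts boundedly on $X$, $Y$ and $S$ if its kernel is a finite measure, or if it is tame for all $(\om,m)$. Smooth dyadic cutoffs in $q$ are of the second kind. A constant matrix mapping $V_\om$ into $V'_\om$ for all $\om$ maps $S(V)$ to $S(V')$. Complex conjugation maps $S(V)$ to $S(\bar V)$.

\subsection{Statement of Proposition \ref{prop:lin} and Theorem \ref{thm:tri}}
\begin{proposition}[Linear estimate]\label{prop:lin}
Let $V,V'$ be polarizations. Let $R(\Xi):V\to V'$ be smooth for $\xi\ne0$ and homogeneous of degree one, with $|R|\ls|q|/|\xi|$ for $|\tau|\ge2|\xi|$. Assume that
\begin{itemize}
\item[(a)] $R(\Xi)V_\om\subset V'_\om$ whenever $\ell_\om(\Xi)=0$;
\item[(b)] $R(\Xi)V_\om=0$ and $R(\Xi)V\subset V'_\om$ whenever $|\Xi|_\om=0$.
\end{itemize}
Then $\nrm{(\zeta R/q)n}_{S_\la(V')}\lap\nrm n_{N_\la(V)}$.
\end{proposition}

\begin{theorem}[Trilinear estimate]\label{thm:tri}
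Let $\cT$ be a trilinear form on $V^1\times V^2\times V^3$ which vanishes on $V^1_\om\times V^2_\om\times V^3_\om$ for every $\om$. Let $u_i$ have spatial frequency in $\la_i/2\le|\xi|\le2\la_i$, with $\nrm{u_i}_{S_{\la_i}(V^i)}\le1$. Assume that one of the $u_i$ has $L^\infty L^2$ norm at most $1$. Then
\[\Big|\int\cT(u_1,u_2,u_3)\,dx\,dt\Big|\lap\min(\la_1,\la_2,\la_3)^{1/2}.\]
\end{theorem}

\subsection{The null structure}
We use the following polarizations, with coefficients in $\mathfrak g\otimes\mathbb C$:
\[V^A_\om=\{A_0+\om\cdot A=0\},\qquad V^\Psi_\om=\{\om\times\Psi=i\Psi\},\qquad V^J_\om=\{\bj=-\varrho\,\om\}.\]
Note that $\om\cdot\Psi=0$ on $V^\Psi_\om$. There are three algebraic facts.

\emph{First}, let $A\in V^A_\om$ and $\Psi\in V^\Psi_\om$. The component of $A$ along $\om$ cancels $A_0$ in $\bj$. This leaves $\bj=i[A_\perp\times\Psi]=\om[A\cdot\Psi]$. So $J$ maps $V^A_\om\times V^\Psi_\om$ into $V^J_\om$, and $\bj$ is orthogonal to $V^\Psi_\om$. Clearly $([A_k,A'_\alpha])_\alpha\in V^A_\om$ whenever $A'\in V^A_\om$. Theorem \ref{thm:tri} thus bounds $J(A,\Psi)$ in $N(V^J)$, bounds $[A_k,A'_\alpha]$ in $N(V^A)$, and applies to the form $\jp{\bj(A,\Psi),\Psi'}$.

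\emph{Second}, $F$ is the real part of the 2-form $\tilde F$ with electric part $\Psi$ and magnetic part $-i\Psi$. For $\Psi\in V^\Psi_\om$ we have $\tilde F_{k0}+\om^l\tilde F_{kl}=-\Psi_k-i(\om\times\Psi)_k=0$. So for each $k$, the map $\Psi\mapsto(F_{k\alpha})_\alpha$ is bounded from $S(V^\Psi)$ to $S(V^A)$.

\emph{Third}, let $\mathcal Cz=-i\xi\times z$, and let $\mathbb P$ be the projection to $\xi^\perp$. The system \eqref{max} reads $(\tau-\mathcal C)\hat\Psi=i\hat\bj$ and $\xi\cdot\hat\Psi=-i\hat\varrho$. Hence $q\hat\Psi=R(\hat\varrho,\hat\bj)$, where
\[R(\varrho,\bj)=-i(\tau+\mathcal C)\mathbb P\bj-iq|\xi|^{-2}\xi\varrho .\]
If $\ell_\om=0$, then $R(1,-\om)=-i(\xi_\perp-i\om\times\xi_\perp)\in V^\Psi_\om$. If $\Xi=k(1,\om)$, then $R(\varrho,\bj)=-ik(1-i\om\times)\mathbb P\bj$, which lies in $V^\Psi_\om$ and vanishes on $V^J_\om$. So $R$ satisfies the hypotheses of Proposition \ref{prop:lin} from $V^J$ to $V^\Psi$. The scalar symbols $q\xi_k/|\xi|^2$ satisfy them from $V^A$ to $V^A$.

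\begin{corollary}\label{cor:lin}
Let $u=P_\la u'$ be smooth, and suppose that $\partial_tu-i\curl u=\bj$ and $\dv u=\varrho$ on $I=[0,t]$, $t\le1$. Then
\[\nrm{1_Iu}_{S_\la(V^\Psi)}\lap\nrm u_{L^\infty L^2(I)}+\nrm{1_I(\varrho,\bj)}_{N_\la(V^J)}.\]
Moreover, $\nrm{\Delta^{-1}\partial_kn}_{S_\la(V^A)}\lap\nrm n_{N_\la(V^A)}$.
\end{corollary}
\begin{proof}
The function $1_Iu$ solves the same system with sources $1_I\varrho$ and $1_I\bj+\delta_0u(0)-\delta_tu(t)$. The part of the boundary terms with $|\tau|\ls\la$ has $N$ norm $\lap\nrm u_{L^\infty L^2}$, by the $L^\infty L^2$ bound for test functions. The part with $|\tau|\gg\la$ contributes a function of $L^2$ norm $\ls\la^{-1/2}\nrm u_{L^\infty L^2}$ which is orthogonal to all atoms. So Proposition \ref{prop:lin} bounds $\zeta1_Iu$.

For $(1-\zeta)1_Iu$, by \eqref{near} we need only the $X$ norm. Its first term is $\ls\nrm u_{L^2(I\times\R^3)}$. For the second term we may assume that $\la$ is large. Then $\tau-\mathcal C$ has an inverse of size $O(\la^{-1})$ on the orthogonal complement of $V^\Psi_v$, and we apply the second line of \eqref{near} to the source.

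The last claim follows from Proposition \ref{prop:lin} and \eqref{near}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:apr}}
Put $\sz_1=\se_1$, and for $\la\ge2$ put
\[\sz_\la=\se_\la+\sup_{0\le t\le T}\Big(\la^{1/2}\nrm{1_{[0,t]}P_\la A}_{S_\la(V^A)}+\la^{-1/2}\nrm{1_{[0,t]}P_\la\Psi}_{S_\la(V^\Psi)}\Big).\]
We treat both parts at once, taking $A'=0$ for (1). Let $\se_\la,\sz_\la$ denote the sums of these quantities over the two solutions, and let $\delta\sz_\la$ refer to their difference. The difference solves \eqref{max} with source $J(A,\delta\Psi)+J(\delta A,\Psi')$. It solves \eqref{ell} with quadratic term $[A_k,\delta A_\alpha]+[\delta A_k,A'_\alpha]$.

Let $\sum^*$ denote the sum over pairs of input frequencies $\kappa\le\kappa'$ that can produce the frequency $\la$. Thus $\kappa'\sim\la$ or $\kappa\sim\kappa'\gtrsim\la$. Fix $\theta=\frac1{20}\min(\epsilon',\epsilon-\epsilon')$.

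\pfstep{Step 1: Space-time norms}
Apply Corollary \ref{cor:lin} and Theorem \ref{thm:tri}. With our normalization, inputs at frequencies $2\le\kappa\le\kappa'$ contribute to $\delta\sz_\la$ at most the product of their $\sz$ norms, up to logarithms. There is an extra factor $\kappa/\la$ if $\kappa\ll\la$ and the lower input is a curvature.

Alternatively, we can estimate the source in $L^2$ by putting the lower input in $L^\infty$. (If both inputs are potentials at frequency $1$, we put both in $L^4_x$.) This gives $\kappa$ times the product of the $\se$ norms when $\kappa'\sim\la$. We use this second bound when $\kappa\le\la^\theta$, and obtain
\begin{equation}\label{Z}
\begin{aligned}
\delta\sz_\la\ls{}&(\log2\la)^C\Big(\delta\se_\la+\sum\nolimits^*_{\kappa\le\la^\theta}\kappa(\se_\kappa\delta\se_{\kappa'}+\delta\se_\kappa\se_{\kappa'})\Big)\\
&+\sum\nolimits^*_{\kappa>\la^\theta}(\log2\kappa')^C(\sz_\kappa\delta\sz_{\kappa'}+\delta\sz_\kappa\sz_{\kappa'}).
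\end{aligned}
\end{equation}

\pfstep{Step 2: Energy}
We claim that
\begin{equation}\label{E}
\delta\se_\la^2\ls(\delta\se_\la^0)^2+\delta\sz_\la\sum\nolimits^*(\log2\kappa')^C\Big(\min\big(1,\tfrac\kappa\la\big)\sz_\kappa\delta\sz_{\kappa'}+\delta\sz_\kappa\sz_{\kappa'}\Big).
\end{equation}
When $A'=0$, the last product in each sum of \eqref{Z} and \eqref{E} can be omitted.

For the curvature, pair the first equation of \eqref{max} for the difference with $P_\la^2\delta\Psi$, and integrate over $[0,t]$. Estimate the resulting trilinear terms by Theorem \ref{thm:tri}, or by H\"older and Bernstein if one frequency is $1$. All terms are as claimed, except $\bj(P_\kappa A,\delta\Psi)$ with $\kappa\ll\la$, for which we must still gain $\kappa/\la$.

The operator $\bj(P_\kappa A,\cdot)$ is pointwise skew-Hermitian, so only its commutator with $P_\la$ contributes. This commutator equals
\[\int k_\la(y)\,\bj\big(P_\kappa A(x-y)-P_\kappa A(x),\,\delta\Psi(x-y)\big)\,dy,\]
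where $k_\la$ is the kernel of $P_\la$. The difference $P_\kappa A(\cdot-y)-P_\kappa A$ is the convolution of $P_\kappa A$ with a kernel of $L^1$ norm $O(\kappa|y|)$. Translation invariance now gives the factor $\kappa/\la$.

For the potential at frequencies $\la\ge2$, and for $P_1A_0$, we use \eqref{ell} and Bernstein's inequality at fixed time. The quadratic terms contribute $\min(1,\kappa/\la)$ times the product of the $\se$ norms. For $P_1A_k$ we integrate \eqref{low}. This proves \eqref{E}.

\pfstep{Step 3: Conclusion}
Take $\gamma$ as in the statement for (1), and $\gamma_\la=\la^{\epsilon'}$ for (2). Put
\begin{align*}
\cE&=\nrm{\la^\epsilon\se_\la}_{\ell^2},&\cZ&=\sup_\la\la^{\epsilon-2\theta}\sz_\la,\\
\delta\cE&=\nrm{\gamma_\la\delta\se_\la}_{\ell^2},&\delta\cZ&=\sup_\la\gamma_\la\la^{-2\theta}\delta\sz_\la .
\end{align*}
All four are finite for regular solutions.

In \eqref{Z}, the factor $\la^{-2\theta}$ absorbs the losses on the first line. On the second line $\kappa\gtrsim\kappa'^\theta$, so the decay of $\sz_\kappa$ absorbs the logarithms in the first product. The second product occurs only in (2), where it gains $\kappa'^{-(\epsilon-\epsilon')}$.

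After multiplication by $\gamma_\la^2$, the last term of \eqref{E} is $\ls(\la^{7\theta-\epsilon}+\la^{5\theta-(\epsilon-\epsilon')})\cZ\,\delta\cZ^2$, which is summable in $\la$. Therefore
\[\delta\cZ\ls(1+\cE)\,\delta\cE+\cZ\,\delta\cZ,\qquad\delta\cE^2\ls\nrm{\gamma_\la\delta\se_\la^0}_{\ell^2}^2+\cZ\,\delta\cZ^2 .\]

First take $A'=0$ and $\gamma_\la=\la^\epsilon$. Since $\nrm u_{S_\la}\ls\la\nrm u_{L^2}$, the quantity $\cE+\cZ$ is continuous in $T$, and it is $O(\varepsilon_0)$ at $T=0$. A continuity argument gives
\begin{equation}\label{small}
\cE+\cZ\ls\nrm{\la^\epsilon\se^0_\la}_{\ell^2}\le\varepsilon_0 .
\end{equation}
Parts (1) and (2) now follow by absorbing the nonlinear terms. \qed

\section{Linear estimate: Proof of Proposition \ref{prop:lin}}\label{sec:lin}
Let $\cG=\zeta R/q$, and let $\Pi,\Pi'$ denote the projections for $V,V'$. For $|\tau|\ls\la$, Taylor's formula and the hypotheses give
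\begin{equation}\label{tay}
|R\Pi_\om|+|\Pi_\om'^\perp R|\ls|\Xi|_\om,\qquad\Pi_\om'^\perp R\Pi_\om=\ell_\om R_0,
\end{equation}
where $R_0$ is a symbol of order zero. On $\tilde\Omega$ we have $q\sim m^2$ and $|\Xi|_\om\sim m$. Hence
\begin{equation}\label{tame}
m\cG\Pi_\om\text{ and }m\Pi_\om'^\perp\cG\text{ are tame},\qquad m\Pi_\om'^\perp\cG\Pi_\om=(\ell_\om/m)\,b\ \text{ with $b$ tame}.
\end{equation}

\pfstep{Step 1: Pairing two atoms}
Let $\fa,\fa'$ be atoms with parameters $(\om,m)$ and $(\om',m')$ whose Fourier supports meet. Then $m\sim m'$, and $\vartheta=|\om-\om'|\ls m/\la$ by \eqref{geo1}. We claim that
\begin{equation}\label{pair}
\vartheta m|\jp{\fa,\fa'}|\ls1,\qquad|\jp{\ell_\om\fa,\fa'}|\lap1 .
\end{equation}
Each piece of one atom meets $O(1)$ pieces of the other. So the first bound follows from Lemma \ref{lem:wt}(1) and Cauchy-Schwarz.

For the second, localize to $\jp{\ell_\om}\sim\sigma$ and $\jp{\ell_{\om'}}\sim\sigma'$. If $\sigma\ls\sigma'$, use the $L^2$ bounds $\sigma^{-1/2}$ and $\sigma'^{-1/2}$. If $\sigma\gg\sigma'$, then $\sigma\ls\vartheta m$ by \eqref{geo2}. Since $\sigma^{-1}\ell_\om Q_\sigma\fa$ is a bounded multiple of an atom, the first bound applies.

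\pfstep{Step 2: Decomposition of the source}
Let $\nrm n_N\le1$. Then $|\jp{n,\varphi}|\le\nrm\varphi_X+\nrm\varphi_Y$, with the norms of $V^\perp$. By the Hahn-Banach theorem, $n=n_0+n_1$, where
\[\hat n_0=d^{1/2}g_1+\la^{1/2}\Pi_vg_2,\qquad\nrm{g_1}_{L^2}+\nrm{g_2}_{L^2}\ls1,\]
and $n_1$ lies in the closed absolutely convex hull of the functions $mz\fa$ with $z\in V_\om$, $|z|\le1$. (That hull is weakly compact in $L^2$.)

If $z'\in V_{\om'}^\perp$ and $|z'|\le1$, then $|\jp{z,z'}|\ls|\om-\om'|$. So $|\jp{n_1,z'\fa'}|\ls1$ by \eqref{pair}. The same bound holds for $n$ by the definition of $N$. Hence
\begin{equation}\label{n0}
|\jp{n_0,z'\fa'}|\ls1 .
\end{equation}

\pfstep{Step 3: The term $n_1$}
It suffices to treat $u=m\cG z\fa$. By \eqref{tame}, $\Pi'_\om u$ lies in $C\mathcal A$. The components of $\Pi_\om'^\perp u$ are bounded multiples of $(\ell_\om/m)\fa''$, where $\fa''$ is an atom with the same parameters. Since $|\ell_\om|\ls m^2/\la$, their $L^2$ norm is $\ls\la^{-1/2}$, so their $X$ norm is $O(1)$. Their $Y$ norm is $\lap1$ by \eqref{pair}.

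\pfstep{Step 4: The term $n_0$}
For $|\tau|\gg\la$ we have $|\cG|\ls\la^{-1}$, which gives the $X$ bound there. For $|\tau|\ls\la$, apply \eqref{tay} with $\om=v$. Since $|\Xi|_v\ls d$, and $|q|\sim\la d$ on the support of $\zeta$, we get
\[|\cG\hat n_0|\ls d^{-1/2}(|g_1|+|g_2|),\qquad|\Pi_v'^\perp\cG\hat n_0|\ls\la^{-1/2}(|g_1|+|g_2|).\]
Thus $\nrm{\cG n_0}_X\ls1$.

For the $Y$ norm, test against an atom $\fa$ with parameters $(\om,m)$, and write $n_0=\Pi_\om^\perp n_0+\Pi_\om n_0$. The first term is bounded by \eqref{n0}, because $m\Pi_\om'^\perp\cG$ is tame. In the second, the symbol is $O(|\ell_\om|/m)=O(|\ell_\om|^{1/2}\la^{-1/2})$. So this term is $\ls\la^{-1/2}\nrm{n_0}_{L^2}\ls1$. \qed

\section{Trilinear estimate: Proof of Theorem \ref{thm:tri}}\label{sec:tri}
We may assume that $\mu:=\la_1\le\la_2\sim\la_3\sim\la$. We call a factor \emph{conic} if it is measured in $X$ or in $X\cap Y$, and \emph{atomic} if it has the form $z\fa$ with $z\in V_\om$. All factors have spatial frequency in $\la_i/4\le|\xi|\le4\la_i$.

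We use the hypothesis on $\cT$ in one way only. For any $\om$, the integrand is a finite sum of products of three scalar components, at least one of which is a component of some $\Pi_\om^\perp u_i$.

Suppose that $u_i$ is supported in $\{|\tau|\ls\la_i,\ |\Xi|_\om\ls M\}$, and is either conic, or atomic with direction within $O(M/\la_i)$ of $\om$. Then \eqref{geo1} and \eqref{pol} give
\begin{equation}\label{split}
\Pi_\om^\perp u_i=\frac M{\la_i}\,\tilde u_i+\la_i^{-1/2}g_i .
\end{equation}
Here $\tilde u_i$ is a wave of the same kind as $u_i$, and $g_i\in L^2$. Both have the Fourier support of $u_i$, and their norms are bounded by that of $u_i$.

\subsection{Preliminary estimates}
\begin{lemma}[Products with an atom]\label{lem:prod}
Let $\fa_j$ be a piece of an atom with parameters $(\om,m)$. Let $f$ be a wave of norm $\le1$ at frequency $\la'$, supported in $|\Xi|_\om\ls m$ and in one slab of length $m$. If $f$ is flat, assume that its direction satisfies $\la'|\om'-\om|\ls m$. Put $\nu=\min(m,\la')$. Then
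\begin{enumerate}
\item $|\fa_jf|\lap(\nu/m)^{1/2}\,\cW(\om,r)$ for all $1\le r\ls m$;
\item $\nrm{\fa_jQ_\sigma f}_{L^2L^1}\lap(\nu/m)^{1/2}\sigma^{-1/2}$;
\item $\nrm{Q_\sigma(\fa_jf)}_{L^2L^1}\lap\sigma^{-1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The spatial frequency of $f$ lies in a cube of side $O(\nu)$. So (1) follows from Lemma \ref{lem:wt}(2).

For (2), let $w=m^{3/2}|\fa_j|$. By Cauchy-Schwarz, the norm is at most $m^{-3/2}(\int w|Q_\sigma f|^2)^{1/2}$. It suffices to show $\int w|Q_\sigma f|^2\lap\nu^2m/\sigma$. The part of $f$ with modulation $\gtrsim\sigma$ contributes $\nu^3/\sigma$, by Lemma \ref{lem:wave}(1). Now let the modulation be $\ll\sigma$.
\begin{itemize}
\item If $f$ is conic, then $\sigma\ls\nu^2/\la'$ by \eqref{geo1}. Lemma \ref{lem:wave}(2) gives the bound $\nu\la'\ls\nu^3/\sigma$.
\item If $f$ is flat, then $\sigma\ls\nu|\om-\om'|$ by \eqref{geo2}. Lemmas \ref{lem:wave}(3) and \ref{lem:wt}(1) give the bound $m\nu/|\om-\om'|\ls\nu^2m/\sigma$.
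\end{itemize}

For (3), we have $\nrm{Q_{\gtrsim\sigma}\fa_j\cdot f}_{L^2L^1}\le\nrm{Q_{\gtrsim\sigma}\fa_j}_{L^2}\nrm f_{L^\infty L^2}\lap\sigma^{-1/2}$. In the remaining term $f$ can be localized to $\jp{\ell_\om}\sim\sigma$, and (2) applies to the piece $Q_{\ll\sigma}\fa_j$.
\end{proof}

\begin{lemma}[Use of the $Y$ norm]\label{lem:test}
Let $u$ be a conic factor at frequency $\la'$, with $|\tau|\ls\la'$ and $\nrm u_X+\nrm u_Y\le1$. Let $\rho=\sum_nc_n\rho_n$, where $\rho_n$ has spatial frequency in $\{|\om\cdot\xi-nm|+|\xi_\perp|\ls m\}$ and $m\ge1$. Assume one of the following:
\begin{itemize}
\item[(A)] $|\rho_n|\in\cW(\om,r)$ for all $1\le r\ls m$, and $\nrm{Q_\sigma\rho_n}_{L^2L^1}\le\sigma^{-1/2}$ for all $\sigma$;
\item[(B)] $|\rho_n|\in\cW(\om,m)$, $\nrm{\jp{\ell_\om}^{1/2}\hat\rho_n}_{L^2}\le m^{3/2}$, and $d\gtrsim m^2/\la'$ on the common Fourier support of $u$ and $\bar\rho$.
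\end{itemize}
Then, with $\bar m=\min(m,\la')$,
\[\Big|\int\rho\,\Pi_\om^\perp u\Big|\lap\bar m^{1/2}\nrm c_{\ell^2}.\]
\end{lemma}
\begin{proof}
Normalize $\nrm c_{\ell^2}=1$. For dyadic $r\ge\la'^{1/2}$, let $\Gamma_r$ be a smooth cutoff to $\Omega(\om,r)$ at frequency $\la'$. We choose these so that, on the support of $u$, the sum $\Gamma=\sum_r\Gamma_r$ equals $1$ unless $|\xi_\perp|^2\ls\la'\jp{\ell_\om}$.

\pfstep{The terms $\Gamma_r\rho$}
Only $r\ls\bar m$ contribute, and in case (B) only $r\sim m$. Cut $\Gamma_r\rho_n$ into $O(\bar m/r)$ slabs of length $r$. Each is $\lap r^{3/2}$ times a piece of an atom of mass $r$; in case (A) this uses Bernstein's inequality. So $\Gamma_r\rho$ is $\lap r^{3/2}(\bar m/r)^{1/2}=\bar m^{1/2}r$ times an atom. The definition of the $Y$ norm gives the claim.

\pfstep{The term $(1-\Gamma)\rho$}
Here $|q|\ls\la'\jp{\ell_\om}$, so $d\ls\jp{\ell_\om}$. By \eqref{pol},
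\[|\Pi_\om^\perp\hat u|\ls\big(\jp{\ell_\om}/(\la'd)\big)^{1/2}u^* .\]
In case (B) this is $\ls m^{-1}\jp{\ell_\om}^{1/2}u^*$, and Cauchy-Schwarz gives the bound $m^{1/2}$.

In case (A), localize to $\jp{\ell_\om}\sim\sigma$ and to the spatial frequencies of $\bar\rho_n$. The resulting part of $(1-\Gamma)\Pi_\om^\perp u$ is a conic wave in a cube of side $O(\bar m)$. Its norm is $\ls(\sigma/\la')^{1/2}c_n'$, where $\sum c_n'^2\ls1$. By Lemma \ref{lem:wave}(2), its $L^2L^\infty$ norm is $\lap(\sigma\bar m)^{1/2}c_n'$. Pair it with $c_nQ_\sigma\rho_n$ and sum over $n$ and $\sigma$.
\end{proof}

\begin{lemma}[Interactions with a large modulation]\label{lem:mod}
Let $\om\in S^2$ and $\mu^{1/2}\ls M\ls\mu$. Suppose that the factors are supported in $|\Xi|_\om\ls M$. Suppose that each is either conic with $X$ norm $\le1$, or atomic with mass $\le M$, and that:
\begin{enumerate}
\item if $u_2$ is atomic, its direction is $\om$;
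\item if $u_i$ is atomic for $i=1$ or $3$, then $u_2$ is atomic, and the direction of $u_i$ satisfies $|\om_i-\om|\sim M/\la_i$;
\item either $u_3$ is conic with $d\gtrsim M^2/\mu$, or $u_1$ is conic with $d\gtrsim M^2/\mu$ and $\nrm{u_1}_Y\le1$.
\end{enumerate}
Then $|\int\cT(u_1,u_2,u_3)|\lap\mu^{1/2}$.
\end{lemma}
\begin{proof}
Cut the factors into slabs of length $M$. The factor $u_1$ has $O(\mu/M)$ slabs. By Cauchy-Schwarz, a bound $M^{1/2}$ for each triple of normalized slabs is sufficient. Let $f_i$ be a normalized slab of a component of $u_i$ or $\tilde u_i$. We have
\begin{equation}\label{ff}
\nrm{f_2f_i}_{L^2}\lap(M\la_i)^{1/2}\qquad(i=1,3).
\end{equation}
This follows from Lemma \ref{lem:wave}(2) if $u_i$ is conic, and from \eqref{bil} if it is atomic. Also $\nrm{f_i}_{L^\infty}\lap M^{3/2}$, and the factor in hypothesis (3) has $L^2$ norm $\ls\mu^{1/2}/M$.

\pfstep{Case 1: $u_3$ has large modulation}
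Insert \eqref{split}. Up to logarithms, the terms with some $\tilde u_i$, with $g_3$, and with $g_1$ or $g_2$ are bounded respectively by
\[\frac M\mu\cdot\frac{\mu^{1/2}}M\cdot(M\mu)^{1/2},\qquad\la^{-1/2}(M\mu)^{1/2},\qquad\mu^{-1/2}\cdot\frac{\mu^{1/2}}M\cdot M^{3/2}.\]
Each of these is $\ls M^{1/2}$.

\pfstep{Case 2: $u_1$ has large modulation}
If $\Pi_\om^\perp$ falls on $u_2$ or $u_3$, insert \eqref{split}. The two terms are bounded by
\begin{equation}\label{err}
\frac M\la\cdot\frac{\mu^{1/2}}M\cdot(M\la)^{1/2}\qquad\text{and}\qquad\la^{-1/2}\cdot\frac{\mu^{1/2}}M\cdot M^{3/2},
\end{equation}
which are again $\ls M^{1/2}$.

It remains to bound the terms where $\Pi_\om^\perp$ falls on $u_1$. We apply Lemma \ref{lem:test}(B) with $m=M$, grouping the products $f_2f_3$ according to their output slab. There are $O(\mu/M)$ relevant output slabs, each with coefficient $O(1)$. So the lemma will give $\mu^{1/2}$ once we check (B) for $f_2f_3$.

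The bound $\nrm{\jp{\ell_\om}^{1/2}\widehat{f_2f_3}}_{L^2}\lap M^{3/2}$ holds on the region $|\ell_\om|\ls1+M^2/\la$, by \eqref{ff} and the trivial bound $\nrm{f_2f_3}_{L^2}\lap M^{3/2}$. On $|\ell_\om|\sim\sigma\gg1+M^2/\la$, one of the factors has $|\ell_\om|\gtrsim\sigma$. By \eqref{geo1} and \eqref{geo2}, that factor is conic with $d\gtrsim\sigma$, and we use $L^2\times L^\infty$.

If $u_3$ is conic, then $|f_2f_3|\le|f_2|^2+|f_3|^2\lap\cW(\om,M)$ by Lemma \ref{lem:wave}(3), and we are done.

If $u_3$ is atomic, then $|\ell_\om|+|\ell_{\om_3}|\ls M^2/\la$ on the Fourier support of $f_2f_3$. Let $\tilde Q$ be a smooth cutoff which equals $1$ on this support and is adapted to its cube and to this modulation bound. With $\Sigma=\{|f_3|\le|f_2|\}\subset\R^{1+3}$, write
\[f_2f_3=\tilde Q(1_\Sigma f_2f_3)+\tilde Q(1_{\Sigma^c}f_2f_3).\]
Both terms have $L^2$ norm $\lap(M\la)^{1/2}$. Up to logarithms, the first satisfies (B) with direction $\om$, and the second with direction $\om_3$. In the second term we replace $\Pi_\om^\perp u_1$ by $\Pi_{\om_3}^\perp u_1$. The error is $O(M/\la)u_1$, and it is bounded by the first expression in \eqref{err}.
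\end{proof}

\subsection{Completion of the proof}
\pfstep{Step 1: Large time frequencies}
Split each $u_i$ smoothly at $|\tau|\sim C\la_i$, with $C$ large. The high part has $L^2$ norm $\ls\la_i^{-1/2}$, and the low part has $L^\infty L^2$ norm $\lap1$.

If at least two factors are high, put two high factors in $L^2$ and the third factor in $L^\infty L^2$. When all three are high, the hypothesis of the theorem provides that third factor. Bernstein's inequality for $u_1$ gives the bound $\mu\la^{-1/2}\ls\mu^{1/2}$.

In all other terms $|\tau_2|,|\tau_3|\ls\la$, and so $|\tau_1|\ls\la$. There the form is continuous on $L^2$. We may thus assume that each factor is either conic with $\nrm{u_i}_X+\nrm{u_i}_Y\ls1$, or atomic.

\pfstep{Step 2: Reduction to $|\tau_1|\ls\mu$}
The part of $u_1$ with $|\tau|\ge C_1\mu$, where $C_1$ is large, has $L^2$ norm $\ls\mu^{-1/2}$. It contributes only if $\la\gg\mu$. Let $f,g$ be components of $u_2,u_3$. It suffices to show that $\widehat{fg}$ has $L^2$ norm $\lap\mu$ on $\{|\xi|\ls\mu,\ |\tau|\ge C_1\mu\}$.

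After decomposing into cubes of side $\mu$, this bound holds in two situations: when one factor is conic with $d\gtrsim\mu$, by Lemma \ref{lem:wave}(1), and when the velocities are separated by $\sim1$, by \eqref{bil}. So assume $d\ll\mu$ for conic factors. If both are conic, then $\tau_2$ and $\tau_3$ must have the same sign, and the velocities are nearly opposite.

Otherwise, let $f$ be the atomic factor of larger mass, with parameters $(\om,m)$, and let $M=\max(m,\mu)$. The relevant part of $g$ has $|\xi_\perp|+d\ls M$. So its velocity is within $O(M/\la)$ of $\om$ or of $-\om$. If $M\ll\la$, the part near $-\om$ has separated velocity. What remains has $|\Xi|_\om\ls M$. If $m\le\mu$, it produces only $|\tau|\ls\mu$. If $m>\mu$, only $Q_\sigma(fg)$ with $\sigma\gtrsim\mu$ matters. Lemma \ref{lem:prod}(3), Bernstein's inequality and Cauchy-Schwarz over the slabs give the bound $\mu^{3/2}\sigma^{-1/2}\ls\mu$.

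From now on $|\tau_i|\ls\la_i$ for all $i$.

\pfstep{Step 3: Three conic factors}
Decompose each factor dyadically in $d$, using smooth cutoffs in $q$. Let $d_*$ be the largest modulation. By symmetry it is attained by $u_1$ or $u_3$.

If $u_3$ has modulation $\gtrsim\mu$, use $\nrm{u_3}_{L^2}\nrm{u_1}_{L^2L^\infty}\nrm{u_2}_{L^\infty L^2}\lap\mu^{-1/2}\mu$. Otherwise $d_*\ls\mu$, and we put $M=(\mu d_*)^{1/2}$. Split $u_2$ according to caps of radius $M/\la$ containing $v(\Xi_2)$. For the cap centered at $\om$, \eqref{geo1} and \eqref{geo3} give $|\Xi_i|_\om\ls M$ for all $i$. In particular $|v(\Xi_3)-\om|\ls M/\la$, so the corresponding parts of $u_3$ have bounded overlap. Apply Lemma \ref{lem:mod} to each cap and sum by Cauchy-Schwarz.

\pfstep{Step 4: Interactions near the axis of an atom}
Suppose now that some factor is atomic. Choose an atomic factor $z\fa$ of largest mass, and call it \emph{principal}. Let its parameters be $(\om,m)$ and its frequency $\la_0$. Split the other two factors smoothly according to the size of $|\Xi|_\om$.

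By the triangle inequality, either both have $|\Xi|_\om\ls m$, or both have $|\Xi|_\om\sim M$ for a dyadic $M\gg m$. An atomic factor at frequency $\la'$ with direction $\om'$ has $\la'|v-\om'|+d\ls m$ on its support. By \eqref{geo1}, it satisfies $\la'|\om'-\om|\ls m$ in the first situation, and $\la'|\om'-\om|\sim M$ in the second. In this step we treat the first situation.

Since $\Pi_\om^\perp z=0$, we must bound integrals $\int\fa fg$. Here $f$ is a component of one remaining factor, and $g$ is a component of $\Pi_\om^\perp$ applied to the other. Let $\la_f,\la_g$ be their frequencies, and put $\nu=\min(m,\la_f)$ and $\bar m=\min(m,\la_g)$. Write $\fa=\sum c_j'\fa_j$, and $f=\sum c_k''f_k$ in normalized slabs of length $m$. Then
\[\fa f=\sum_nc_n\rho_n,\qquad c_n\rho_n=\sum_{j+k=n}c_j'c_k''\fa_jf_k,\qquad c_n=\Big(\frac\nu m\Big)^{1/2}\sum_{j+k=n}|c_j'c_k''| .\]
By Lemma \ref{lem:prod}(1), $|\rho_n|\lap\cW(\om,r)$ for all $r\ls m$. Keeping only the indices $n$ that interact with $g$, we have
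\[\bar m^{1/2}\nrm c_{\ell^2}\ls\mu^{1/2}.\]
Indeed, if $\mu\gtrsim m$, one of the indices $j,k,n$ takes $O(\mu/m)$ values. If $\mu\ll m$, then either $\nu=\mu$ and $k$ takes $O(1)$ values, or $\bar m=\mu$ and $n$ takes $O(1)$ values. So it suffices to prove $|\int\fa fg|\lap\bar m^{1/2}\nrm c_{\ell^2}$.

\pfstep{Case 4.1: $g$ comes from an atomic factor}
Then $g$ is $O(|\om-\om'|)$ times an atom $\fa'$ with direction $\om'$ and mass $m'\le m$. For each piece $\fa_i'$, Lemma \ref{lem:wt}(1) at scale $m'$ gives $|\om-\om'|\int|\rho_n||\fa_i'|\lap m'^{1/2}$. Each $\rho_n$ interacts with $O(\bar m/m')$ pieces, and each piece with $O(1)$ of the $\rho_n$. Cauchy-Schwarz gives the claim.

\pfstep{Case 4.2: $g$ comes from a conic factor and $\nu\sim m$}
By Lemma \ref{lem:prod}(3), the $\rho_n$ satisfy hypothesis (A) of Lemma \ref{lem:test} up to logarithms.

\pfstep{Case 4.3: $g$ comes from a conic factor and $\nu\ll m$}
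Here $\la_f=\mu$ and $\la_g\sim\la_0$. Split $f=f^\flat+f^\sharp$ smoothly, with $|\ell_\om|\le20c_0m^2/\la_0$ on $f^\flat$ and $|\ell_\om|\ge10c_0m^2/\la_0$ on $f^\sharp$. In $\fa_jf^\sharp$, the size of $\ell_\om$ is determined by $f^\sharp$. So Lemma \ref{lem:prod}(2) gives (A) for this part.

The product $\fa_jf^\flat$ is supported in $\tilde\Omega$, where $q\sim m^2$. Split $\fa_j$ as in the proof of Lemma \ref{lem:prod}(3). Using $\nrm{f_k}_{L^\infty}\lap\nu^{3/2}$, Lemma \ref{lem:prod}(2) and Bernstein's inequality, we get
\[\nrm{Q_\sigma(\fa_jf_k^\flat)}_{L^2}\lap\nu^{3/2}\sigma^{-1/2}+m^{3/2}(\nu/m)^{1/2}\sigma^{-1/2}.\]
So this part satisfies (B).

\pfstep{Step 5: Far from the axis, with $u_1$ principal}
Now $u_2$ and $u_3$ are supported in $|\Xi|_\om\sim M\gg m$. Cut them into cubes of side $m$. The atom has $O(\mu/m)$ pieces, so it suffices to obtain the bound $m^{1/2}$ for one piece $\fa_j$ and two normalized cubes. Let $w=m^{3/2}|\fa_j|$. Any normalized cube $f$ of a component of $u_i$ or $\tilde u_i$, $i=2,3$, satisfies
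\[\int w|f|^2\lap m^2\la/M .\]
For the part of a conic factor with $d\gtrsim M$, this follows from Lemma \ref{lem:wave}(1). For the remaining part, after fixing the sign of $\tau$, and for atomic factors, the direction is at distance $\sim M/\la$ from $\om$. Then the bound follows from Lemmas \ref{lem:wave}(3) and \ref{lem:wt}(1).

By \eqref{split} and Bernstein's inequality, a normalized cube $g$ of $\Pi_\om^\perp u_i$ satisfies
\[\int w|g|^2\lap m^2M/\la+m^3/\la\ls m^2M/\la .\]
Cauchy-Schwarz now gives $\int|\fa_jfg|\lap m^{-3/2}m^2=m^{1/2}$.

\pfstep{Step 6: Far from the axis, with a high frequency factor principal}
By symmetry the principal factor is $u_2$. Then $u_1$ and $u_3$ are supported in $|\Xi|_\om\sim M$, and $\la^{1/2}\ls m\ll M\ls\mu$. All atomic factors have $d\ll M^2/\mu$.

If $u_1$ is conic, its part with $d\gtrsim M^2/\mu$ is covered by Lemma \ref{lem:mod}. Otherwise $d(\Xi_1)\ll M^2/\mu$. Then $|v(\Xi_1)-\om|\sim M/\mu$ by \eqref{geo1}, whereas $|v(\Xi_2)-\om|\ls m/\la$. By \eqref{geo3}, we must have $d(\Xi_3)\gtrsim M^2/\mu$. So $u_3$ is conic, and Lemma \ref{lem:mod} applies again. This completes the proof of Theorem \ref{thm:tri}, and with it the proof of the Main Theorem. \qed

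\section{The temporal gauge: Proof of Theorem \ref{thm:temp}}\label{sec:temp}
We may assume that $t_0\le1$. In this section $\jp{\cdot,\cdot}$ is the spatial $L^2$ pairing, and $o(\cdot)$ refers to the limit $\la\to\infty$.

\pfstep{Step 1: The data}
Since $s<\frac23$, we can fix $\beta<\frac12$ with $2s-1<\beta s$. Put
\[r=\la^{-\beta},\qquad h=\la^{-s}/\log\la,\qquad\fq=h^2\la .\]
Then $r^s=o(\fq)$, $h=o(\fq)$ and $\la r^2\to\infty$. Choose $X_1,X_2\in\mathfrak g$ with $Z=[X_1,X_2]\ne0$. Let $\psi\ne0$ be a real Schwartz function with $\hat\psi$ compactly supported. Let $a$ be the divergence-free part of
\[hr^{-3/2}\psi(x/r)\,(X_1\cos\la x_1+X_2\sin\la x_1)\,\mathbf e_2,\]
and let $e=0$. These are regular data, and $\nrm a_{H^s}\to0$.

Let $A^\lin=\cos(t|\nabla|)a$ and $E^\lin=\partial_tA^\lin$. Up to errors $o(h)$ in $A^\lin$ and $o(h\la)$ in $E^\lin$, measured in $L^2_x$, the field $A^\lin$ is the average of the two translates of the above profile with velocities $\pm\mathbf e_1$. The one moving to the right contributes $-\frac14\fq Zr^{-3}\psi((x-t\mathbf e_1)/r)^2$ to $[A^\lin\cdot E^\lin]$.

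Let $\phi=Z\varphi(x_1)\exp(-(x_2^2+x_3^2)/r^2)$, where $0\le\varphi\in C_c^\infty(0,t_0)$ and $\varphi\ne0$. The translate moving to the left is negligible on the support of $\phi$, so
\begin{equation}\label{main}
\Big|\int_0^{t_0}\jp{[A^\lin\cdot E^\lin],\phi}\,dt\Big|\gtrsim\fq .
\end{equation}
We have $\nrm\phi_{H^{1-s}}\ls r^s$. By scaling in $(x_2,x_3)$, multiplication by $\phi$ is uniformly bounded on $H^{1/2}$.

\pfstep{Step 2: The solution in the gauge \eqref{G}}
Let $A$ be the solution given by Lemma \ref{lem:reg}. It is bounded in $C_tH^s$. Let $\sigma\in(\frac12,s)$, to be chosen later, and put $\varepsilon=h\la^\sigma$. We claim that on $[0,1]$,
\begin{equation}\label{quad}
\nrm{A_k-A_k^\lin}_{H^{1/2}}+\nrm{E-E^\lin}_{H^{-1/2}}+\nrm{A_0}_{H^{1/2}}\ls\varepsilon^2 .
\end{equation}
By \eqref{small} at regularity $\sigma$, we have $\sz_\kappa\ls\varepsilon\kappa^{-c}$ for some $c>0$. Test \eqref{max} against a divergence-free solution of the free equation, localized in frequency. Its $S$ norm on $[0,t]$ is controlled by Corollary \ref{cor:lin}. Theorem \ref{thm:tri} then shows that the divergence-free part of $\Psi-\Psi^\lin$ is $O(\varepsilon^2)$ in $H^{-1/2}$ at high frequencies. The curl-free part, the low frequencies and the potential are bounded by Bernstein's inequality, using \eqref{max}, \eqref{ell} and \eqref{low}. This proves \eqref{quad}.

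\pfstep{Step 3: Contradiction}
Suppose that $A^\dagger$ is bounded in $C([0,t_0];H^s)$ along a sequence $\la\to\infty$. Let $\partial_tU=UA_0$ with $U(0)=I$, and put $W=U^{-1}\nabla U$. Then
\[A^\dagger=U(A-W)U^{-1},\qquad E^\dagger=UEU^{-1},\qquad\partial_tW=\nabla A_0+[W,A_0].\]
Since $\nabla U=UA-A^\dagger U$ is bounded in $L^3$, multiplication by $U^{\pm1}$ is uniformly bounded on $H^p$ for $|p|\le1$. So $W$ and $\nabla U$ are bounded in $H^s$. Also $\nrm{U-I}_{L^2}\ls\varepsilon^2$ by \eqref{quad}. By interpolation,
\[\nrm{U-I}_{L^\infty}+\nrm W_{H^{1/2}}\ls\varepsilon^{c_1},\]
where $c_1\in(0,1]$ depends only on $s$. Fix $\sigma$ so close to $\frac12$ that $\varepsilon^{2+c_1}=o(\fq)$.

In the temporal gauge the constraint reads $\partial_t\dv A^\dagger=-[A^\dagger\cdot E^\dagger]$. With $\Phi=U^{-1}\phi U$, it follows that
\[\Big|\int_0^{t_0}\jp{[(A-W)\cdot E],\Phi}\,dt\Big|=|\jp{\dv A^\dagger(t_0),\phi}|\ls r^s=o(\fq).\]
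Multiplication by $\Phi$ is uniformly bounded on $H^{1/2}$. So by \eqref{quad} we may replace $A,E$ by $A^\lin,E^\lin$, with an error $O(\varepsilon^{2+c_1})$. In the term $[A^\lin\cdot E^\lin]$ we may then replace $\Phi$ by $\phi$, with an error $O(\varepsilon^{c_1}\fq)$.

In the term $[W\cdot\partial_tA^\lin]$ we integrate by parts in time. The boundary term is $O(h)$. The other terms are $O(\varepsilon^3)$, because $\partial_tW$ is $O(\varepsilon^2)$ in $H^{-1/2}$, $\partial_t\Phi=[\Phi,A_0]$ is $O(\varepsilon^2)$ in $L^3$, and $A^\lin$ is $O(\varepsilon)$ in $H^{1/2}$. Hence the integral in \eqref{main} is $o(\fq)$, which is a contradiction. \qed

\end{document}
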